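\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\pf}{\noindent\textit{Proof.} }
\newcommand{\fin}{\hfill q.e.d.\medskip}

\begin{document}

\title[Uniqueness of the AdS and Kottler spacetimes]{Uniqueness of the AdS and Kottler spacetimes among static vacua with horizons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $(n+1)$-dimensional static vacua with negative cosmological constant and any number of horizons. If the spatial slice of null infinity has scalar curvature at least $(n-1)(n-2)$, we prove that the largest surface gravity is at least $\sqrt{n(n-2)}$, with equality only for the critical Kottler black holes. Hence the uniqueness theorem of Hijazi and Montiel for the AdS spacetime, under the presence of a Killing spinor at infinity, persists when horizons are allowed, up to an optimal temperature. For null infinities of zero or negative scalar curvature we prove uniqueness of the Kottler black holes at every temperature, under a topological condition on one horizon. This includes the four-dimensional black holes of higher genus and positive mass.
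\end{abstract}


\maketitle

\section{Introduction}

Let $(M,g)$ be a connected Riemannian manifold of dimension $n\ge3$ with compact, possibly empty, boundary $\Sigma$. Let $V\in C^\infty(M)$ be positive on $M\setminus\Sigma$ and zero on $\Sigma$. The triple $(M,g,V)$ is a \emph{static vacuum} if the spacetime metric $-V^2dt^2+g$ is Einstein with constant $-n$, that is, if
\begin{equation}\label{vacuum}
\nabla^2V=V(\Ric_g+ng),\qquad \Delta V=nV .
\end{equation}
In that case $R_g=-n(n-1)$. The components $\Sigma_j$ of $\Sigma$ are the \emph{horizons}. It is a standard consequence of (\ref{vacuum}) that each $\Sigma_j$ is totally geodesic and that $|\nabla V|$ is a positive constant $\kappa_j$ on it. This constant is the \emph{surface gravity}, and $\kappa_j/2\pi$ is the temperature. We put
$$\kappa=\max_j\kappa_j$$
and call $\Sigma_j$ a \emph{hottest} horizon if $\kappa_j=\kappa$.

The basic example without horizons is the Anti de Sitter (AdS) spacetime, where $(M,g)$ is the hyperbolic space and $V$ is a multiple of the hyperbolic cosine of the distance to a point. The basic examples with a horizon are as follows. Call a pair of real numbers $(k,\rho)$ \emph{admissible} if $\rho>0$ and
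$$\kappa_{k,\rho}:=\frac{n\rho^2+(n-2)k}{2\rho}>0,$$
and for such a pair set
\begin{equation}\label{f}
m=\tfrac12\rho^{n-2}(\rho^2+k),\qquad f(r)=k+r^2-2mr^{2-n}.
\end{equation}
If $(N,\gamma)$ is a closed connected $(n-1)$-manifold with $\Ric_\gamma=(n-2)k\gamma$, then
$$M=[\rho,\infty)\times N,\qquad g=\frac{dr^2}{f(r)}+r^2\gamma,\qquad V=\sqrt{f(r)}$$
is the \emph{Kottler vacuum} over $(N,\gamma)$ with parameters $(k,\rho)$. Its mass is $m$ and its surface gravity is $\kappa_{k,\rho}$. When $k>0$ we have $\kappa_{k,\rho}\ge\sqrt{n(n-2)k}$, with equality only for $\rho^2=(n-2)k/n$, and we call this solution \emph{critical}. Each larger surface gravity is attained twice, by a \emph{small} and by a \emph{large} black hole. The existence of this minimal temperature goes back to Hawking and Page \cite{HP}.

We say that a static vacuum is \emph{Asymptotically Locally Anti de Sitter} (ALAdS) if $M=\overline M\setminus N$ for a compact manifold $\overline M$ with boundary $\Sigma\sqcup N$, $N\neq\emptyset$, and if $x=V^{-1}$ and $\overline g=V^{-2}g$ extend to $N$ as a $C^2$ function and a $C^2$ metric, with $x=0$ and $dx\neq0$ on $N$. Then $\gamma=\overline g_{|N}$ is the spatial metric of the null infinity $(\R\times N,-dt^2+\gamma)$. We call the vacuum \emph{smoothly} ALAdS if these extensions are smooth. Multiplying $V$ by $c>0$ multiplies both $\kappa^2$ and the scalar curvature $R_\gamma$ by $c^2$.

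The uniqueness of the AdS spacetime among vacua with $\Sigma=\emptyset$ and round $(N,\gamma)$ was studied by Boucher, Gibbons and Horowitz \cite{BGH}, Chru\'sciel and Herzlich \cite{CH}, X. Wang \cite{Wa} and Qing \cite{Q}. Hijazi and Montiel \cite[Theorem 8]{HM} replaced the round sphere by a spinorial condition:

\begin{quote}\emph{A smoothly ALAdS spin static vacuum without horizons is the AdS spacetime if $(N,\gamma)$, with the induced spin structure, carries a non-trivial Killing or parallel spinor.}\end{quote}

We extend this theorem to vacua with horizons, as far as it can be extended (see Theorem \ref{spin}).

\begin{quote}\emph{Let $(M,g,V)$ be a smoothly ALAdS spin static vacuum, possibly with horizons. Suppose that $(N,\gamma)$ is connected and carries a non-trivial Killing or parallel spinor, and write $R_\gamma=(n-1)(n-2)k$. If no horizon has surface gravity greater than $\sqrt{n(n-2)k}$, then $(M,g,V)$ is the AdS spacetime or the critical Kottler vacuum over $(N,\gamma)$. The bound is optimal.}\end{quote}

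The new part of this statement is the case $\Sigma\ne\emptyset$. There we need neither spinors nor an Einstein metric at infinity (see Theorem \ref{threshold}).

\begin{quote}\emph{If an ALAdS static vacuum has a horizon and $R_\gamma\ge(n-1)(n-2)$, then $\kappa\ge\sqrt{n(n-2)}$. Equality holds only for the critical Kottler vacua.}\end{quote}

The closest earlier result is due to Harvie and Y.-K. Wang \cite{HW}. Using inverse mean curvature flow, they obtained this bound and its equality case when $n=3$, $(N,\gamma)$ is a round sphere, and all horizons but one have non-positive Euler characteristic. Here the dimension, the metric at infinity, and the number and topology of the horizons are arbitrary. For vacuum solutions this answers a question of Hickling and Wiseman \cite{HiW}, who asked whether the round sphere minimizes the least black hole temperature, normalized by the scalar curvature of the boundary. It also proves, for static fillings in every dimension, the sharp uniqueness range for Poincar\'e--Einstein fillings of $\Sp^1\times\Sp^{n-1}$ proposed for $n=3$ by Chang, Yang and Zhang \cite[Question 6.2]{CYZ} (see Corollary \ref{fillings}).

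When $k\le0$, which includes the case of parallel spinors, no restriction on the temperature is needed (see Theorem \ref{nonpositive}). For $n=3$ the result reads as follows.

\begin{quote}\emph{If $(N,\gamma)$ is a surface of constant curvature $k\le0$ and some hottest horizon satisfies $\chi(\Sigma_j)\le\chi(N)$, then $(M,g,V)$ is a Kottler vacuum.}\end{quote}

For $k=-1$ this was proved by Lee and Neves \cite{LN} and by Borghini \cite{Bo} under the restriction $\kappa\le1$, which corresponds to $m\le0$. For positive mass, it was reduced in \cite{HW} to a conjectural Penrose inequality. For $k=0$ it was proved in \cite{HW} assuming that no horizon is a sphere.

Our method is to compare $|\nabla V|$ with the corresponding function on a Kottler vacuum. The elliptic inequality behind this comparison is due, for $n=3$, to Chru\'sciel and Simon \cite{CS}, following Beig and Simon \cite{BS}; for higher dimensions see \cite{BM,Bo}. Its zeroth order coefficient has the sign required by the weak maximum principle only when $m\le0$. Borghini \cite{Bo} pointed out that any other proof of the gradient estimate would remove the restriction $\kappa\le1$ from his theorem. We give such a proof by sliding along the whole two-parameter family of Kottler solutions, in the manner of Serrin's sweeping principle. This uses only the strong maximum principle at a contact point, where the sign is irrelevant. When $k>0$ and the horizons are too cold, nothing stops the sliding before the comparison black hole has shrunk to a point, and this yields a contradiction.

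We do not prove that the Kottler vacua are the only black holes with round infinity \emph{above} the critical temperature. In that range we obtain sharp inequalities which characterize the large black hole (Theorem \ref{estimates}).

\section{Comparison of spatial slices with the Kottler family}

Throughout this section $(M,g,V)$ is an ALAdS static vacuum and
$$P=|\nabla V|.$$
Note that $V:M\to[0,\infty)$ is proper. We write $|N|$ for the volume of $(N,\gamma)$, and $|S|$ for the $g$-volume of a hypersurface $S\subset M$. We first recall the behaviour of $P$ at infinity and near the horizons (cf.\ \cite{CS,HM}).

\begin{lemma}\label{ends}
The function $\Phi=V^2-P^2$ extends continuously to $N$, and
\begin{equation}\label{infinity}
\Phi_{|N}=\frac{R_\gamma}{(n-1)(n-2)},\qquad \lim_{b\to\infty}b^{1-n}\,|\{V=b\}|=|N|.
\end{equation}
Along a geodesic leaving a point $y\in\Sigma_j$ orthogonally,
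\begin{equation}\label{horizon}
P^2=\kappa_j^2-\tfrac12\big(n(n-3)+R_{\Sigma_j}(y)\big)V^2+o(V^2).
\end{equation}
\end{lemma}

\pf
Near $N$ we have $g=x^{-2}\overline g$ and $|dx|^2_{\overline g}=1-x^2\Phi$. The formulae for a conformal change give
$$\frac{\nabla^2V}{V}=-\frac{\overline\nabla^2x}{x}+\frac{|dx|_{\overline g}^2}{x^2}\,\overline g,$$
$$\Ric_g=\Ric_{\overline g}+(n-2)\frac{\overline\nabla^2x}{x}+\Big(\frac{\overline\Delta x}{x}-(n-1)\frac{|dx|_{\overline g}^2}{x^2}\Big)\overline g .$$
So (\ref{vacuum}) becomes
$$\overline\Delta x=-nx\Phi,\qquad (n-1)\overline\nabla^2x=-x\,\Ric_{\overline g}.$$
Taking the trace, $R_{\overline g}=n(n-1)\Phi$. Hence $\Phi$ extends continuously, $|dx|_{\overline g}=1$ on $N$, and $N$ is totally geodesic for $\overline g$. Let $e=\overline\nabla x/|\overline\nabla x|_{\overline g}$. Along the gradient lines of $x$, parametrized by $x$,
$$\frac{d}{dx}|dx|^2_{\overline g}=2\overline\nabla^2x(e,e)=-\frac{2x}{n-1}\Ric_{\overline g}(e,e).$$
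Integrating from $x=0$ gives $\Ric_{\overline g}(e,e)=(n-1)\Phi$ on $N$. The Gauss equation $R_\gamma=R_{\overline g}-2\Ric_{\overline g}(e,e)$ now yields the first formula in (\ref{infinity}). The second holds because $b^{1-n}|\{V=b\}|$ is the $\overline g$-volume of $\{x=1/b\}$.

Along the normal geodesic from $y$, with arc length $s$, we have $V=\kappa_js+O(s^2)$ and $\nabla V=\kappa_j\partial_s+O(s)$. By (\ref{vacuum}),
$$\frac{d}{ds}P^2=2V(\Ric_g+ng)(\partial_s,\nabla V).$$
Therefore $P^2=\kappa_j^2+(\Ric_g(\partial_s,\partial_s)_y+n)V^2+o(V^2)$. The Gauss equation for the totally geodesic $\Sigma_j$ reads $2\Ric_g(\partial_s,\partial_s)_y=-n(n-1)-R_{\Sigma_j}(y)$, and (\ref{horizon}) follows.
\fin

Next we introduce the comparison functions. The set of admissible pairs is open, and a pair remains admissible if $k$ or $\rho$ is increased. Let $(k,\rho)$ be admissible and let $m$, $f$ be given by (\ref{f}). The function $r^{n-1}f'(r)/2=r^n+(n-2)m$ is increasing, and it is positive at $r=\rho$ because $f'(\rho)=2\kappa_{k,\rho}$. So $f$ is a diffeomorphism of $[\rho,\infty)$ onto $[0,\infty)$. For $v\ge0$ define $r=r_{k,\rho}(v)\ge\rho$ and $p=p_{k,\rho}(v)>0$ by
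\begin{equation}\label{model}
f(r)=v^2,\qquad p=\tfrac12f'(r)=r+(n-2)mr^{1-n}.
\end{equation}
These are smooth functions of $(k,\rho,v^2)$, and $r/v$ and $p/v$ tend to $1$ as $v\to\infty$. On a Kottler vacuum one has $P=p_{k,\rho}(V)$. From (\ref{model}) we read
\begin{equation}\label{psquare}
p^2=v^2-k+2(n-1)mr^{2-n}+(n-2)^2m^2r^{2-2n},
\end{equation}
\begin{equation}\label{large}
p_{k,\rho}\ge\rho\qquad\text{whenever }\rho^2+k\ge0 .
\end{equation}

\begin{lemma}\label{ode}
Denoting by a prime the derivative of $r$ and $p$ with respect to $v$, we have
\begin{equation}\label{first}
r'=\frac vp,\qquad nv-pp'=(n-1)\frac{vp}{r},\qquad (r^{n-1}p)'=\frac{nvr^{n-1}}{p},
\end{equation}
\begin{equation}\label{second}
p^2p''+nvp'=\frac{(nv-pp')^2}{(n-1)p}+\frac{p^2p'}{v}\qquad(v>0),
\end{equation}
\begin{equation}\label{zero}
p^2=\kappa_{k,\rho}^2-\tfrac12\Big(n(n-3)+\frac{(n-1)(n-2)k}{\rho^2}\Big)v^2+O(v^4).
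\end{equation}
\end{lemma}

\pf
Differentiating $f(r)=v^2$ gives $r'=v/p$. Differentiating $r^{n-1}p=r^n+(n-2)m$ gives the third identity in (\ref{first}), and expanding it gives the second. Thus $p'/v=n/p-(n-1)/r$. Differentiate this and multiply by $vp^2$ to get
$$p^2p''-\frac{p^2p'}{v}=-nvp'+(n-1)\frac{v^2p}{r^2},$$
which is (\ref{second}). Finally, $d(p^2)/d(v^2)=n-(n-1)p/r$, and evaluating at $v=0$ gives (\ref{zero}).
\fin

The next lemma is the form of the elliptic inequality of \cite{BS,CS} that we need.

\begin{lemma}\label{contact}
Let $(k,\rho)$ be admissible and $p=p_{k,\rho}$. Suppose that $P\le p(V)$ near a point $y\in M\setminus\Sigma$, with equality at $y$. Then $P=p(V)$ near $y$, and the level sets of $V$ are umbilical there.
\end{lemma}

\pf
Since $P(y)>0$, the function $P$ and the unit field $\nu=\nabla V/P$ are smooth near $y$. Put $X=\nabla^2V(\nu,\nu)=\partial_\nu P$. Let $\nabla^\top P$ be the part of $\nabla P$ tangent to the level sets of $V$. Let $A$ be their second fundamental form, $A^\circ$ its trace-free part, and $H=(nV-X)/P$ its trace. The Bochner formula and (\ref{vacuum}) give
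$$P\Delta P+|\nabla P|^2=|\nabla^2V|^2+\frac{P^2X}{V}.$$
Moreover $|\nabla P|^2=X^2+|\nabla^\top P|^2$ and $|\nabla^2V|^2=X^2+2|\nabla^\top P|^2+P^2|A|^2$. Hence
$$\Delta P=\frac{|\nabla^\top P|^2}{P}+P|A^\circ|^2+F(V,P,X),$$
where
$$F(v,P,X)=\frac{(nv-X)^2}{(n-1)P}+\frac{PX}{v}.$$
Let $w=P-p(V)$. Then $X=\partial_\nu w+p'P$ and $\Delta(p(V))=p''P^2+nVp'$, so
\begin{equation}\label{w}
\Delta w=\frac{|\nabla^\top P|^2}{P}+P|A^\circ|^2+G(V,w,\partial_\nu w),
\end{equation}
with
$$G(v,s,t)=F\big(v,\,p+s,\,t+p'(p+s)\big)-p''(p+s)^2-nvp'.$$
The function $G$ is smooth for $v>0$ and $p+s>0$, and (\ref{second}) says that $G(v,0,0)=0$. Therefore, near $y$, we can write $G(V,w,\partial_\nu w)=cw+\beta\,\partial_\nu w$ with bounded functions $c$ and $\beta$. As $w\le0$, it follows from (\ref{w}) that
$$\Delta w-\beta\,\partial_\nu w-|c|\,w\ge(c-|c|)w\ge0 .$$
Since $w$ attains the maximum value $0$ at $y$, the strong maximum principle \cite[Theorem 3.5]{GT} gives $w=0$ near $y$. Then (\ref{w}) gives $A^\circ=0$.
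\fin

\begin{lemma}\label{kottler}
If $P=p_{k,\rho}(V)$ on all of $M$, then $\Ric_\gamma=(n-2)k\gamma$ and $(M,g,V)$ is the Kottler vacuum over $(N,\gamma)$ with parameters $(k,\rho)$.
\end{lemma}

\pf
The proper function $V$ has no critical points. So $\Sigma\neq\emptyset$, and the flow of $\nabla V/P^2$ identifies $M$ with $[0,\infty)\times\Sigma$, with $V=v$ and $g=p^{-2}dv^2+g_v$. By Lemma \ref{contact} the level sets are umbilical, and by (\ref{first}) their mean curvature is $(nv-pp')/p=(n-1)v/r$. Hence
$$\partial_vg_v=\frac{2v}{rp}\,g_v=\frac{2r'}{r}\,g_v,$$
so that $g_v=r^2h$ for a fixed metric $h$. Using $r$ as a coordinate, $g=dr^2/f+r^2h$ and $V=\sqrt f$. Since $V^{-2}g_v\to h$ as $v\to\infty$, we can identify $(\Sigma,h)$ with $(N,\gamma)$. On vectors tangent to the level sets,
$$\Ric_g=\Ric_h-\big(rp+(n-2)f\big)h,\qquad \nabla^2V=V\,rp\,h .$$
So (\ref{vacuum}) gives $\Ric_h=(2rp+(n-2)f-nr^2)h=(n-2)kh$.
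\fin

We come to the sliding argument. The parameter $k$ in the next lemma need not be the curvature at infinity, and this freedom will be essential.

\begin{lemma}\label{sliding}
Let $0\le a<b\le\infty$ and let $(k,\rho_0)$ be admissible. Suppose that, for every $\rho\ge\rho_0$, the inequality
\begin{equation}\label{strict}
P<p_{k,\rho}(V)
\end{equation}
holds on $\{V=a\}$ and, if $b<\infty$, on $\{V=b\}$. If $b=\infty$, suppose also that $R_\gamma>(n-1)(n-2)k$ on $N$. Then (\ref{strict}) holds on $\{a\le V\le b\}$ for every $\rho\ge\rho_0$.
\end{lemma}

\pf
Suppose first that $b<\infty$, so that $K=\{a\le V\le b\}$ is compact. By (\ref{large}), inequality (\ref{strict}) holds on $K$ for all large $\rho$. If it fails for some $\rho\ge\rho_0$, there is a largest value $\rho_1$ for which it fails. By continuity, $P\le p_{k,\rho_1}(V)$ on $K$, and the set $Z\subset K$ where equality holds is non-empty and compact. By hypothesis $Z\subset\{a<V<b\}$, so $Z$ is open in $M$ by Lemma \ref{contact}. This is impossible, because $M$ is connected and non-compact.

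Now let $b=\infty$. By Lemma \ref{ends} there is $\varepsilon>0$ such that $P^2\le V^2-k-\varepsilon$ wherever $V$ is large. By (\ref{psquare}),
$$p_{k,\rho}(v)^2\ge v^2-k+2(n-1)mr^{2-n}.$$
The last term is non-negative unless $\rho_0\le\rho<\sqrt{-k}$. In that range $m$ is bounded and $r^2\ge v^2-k-2|m|\rho_0^{2-n}$, so this term tends to $0$ uniformly as $v\to\infty$. Hence there is $b_0>a$ such that (\ref{strict}) holds on $\{V\ge b_0\}$ for every $\rho\ge\rho_0$. The first case, applied to $[a,b_0]$, completes the proof.
\fin

We shall use twice the following observation, which follows from (\ref{large}) for large $\rho$ and from uniform continuity for bounded $\rho$.

\begin{quote}$(*)$ \emph{Let $(k,\rho_*)$ be admissible and suppose that $P<p_{k,\rho}(1)$ on $\{V=1\}$ for all $\rho\ge\rho_*$. Then, for every sufficiently small $\delta>0$, the pairs $(k',\rho)$ with $|k'-k|\le\delta$ and $\rho\ge\rho_*-\delta$ are admissible and satisfy $P<p_{k',\rho}(1)$ on $\{V=1\}$.}\end{quote}

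\begin{proposition}\label{gradient}
Suppose that $\Sigma\ne\emptyset$ and $R_\gamma\ge(n-1)(n-2)k$. Let $\rho_0>0$ be such that $\kappa_{k,\rho}\ge\kappa$ for all $\rho\ge\rho_0$. Then either $(M,g,V)$ is a Kottler vacuum with parameters $(k,\rho)$ for some $\rho\ge\rho_0$, or
$$P<p_{k,\rho}(V)\quad\text{on }M\setminus\Sigma,\quad\text{for every }\rho\ge\rho_0 .$$
\end{proposition}

\pf
Assume that the first alternative does not hold. By Lemmas \ref{contact} and \ref{kottler} and the connectedness of $M\setminus\Sigma$, if $\rho\ge\rho_0$ and
\begin{equation}\label{weak}
P\le p_{k,\rho}(V)\quad\text{on }M,
\end{equation}
then this inequality is strict on $M\setminus\Sigma$. So it suffices to prove (\ref{weak}) for all $\rho\ge\rho_0$.

Choose $\rho_1\ge\rho_0$ such that $\kappa_{k-1,\rho}>\kappa$ for all $\rho\ge\rho_1$. For $k-1\le k'<k$, Lemma \ref{sliding} applies to $(k',\rho_1)$ with $a=0$ and $b=\infty$. Letting $k'\to k$ we obtain (\ref{weak}) for all $\rho\ge\rho_1$.

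Let $\rho_*$ be the infimum of the numbers $\rho_1\ge\rho_0$ such that (\ref{weak}) holds for all $\rho\ge\rho_1$. By continuity (\ref{weak}) holds for all $\rho\ge\rho_*$, and it is strict on $\{V=1\}$. Suppose that $\rho_*>\rho_0$, and take $\delta<\rho_*-\rho_0$ as in $(*)$. We perturb $k$ in opposite directions on the two sides of $\{V=1\}$.

If $k-\delta<k'<k$, then $R_\gamma>(n-1)(n-2)k'$. So Lemma \ref{sliding} gives $P<p_{k',\rho}(V)$ on $\{V\ge1\}$ for all $\rho\ge\rho_*-\delta$.

If $k<k'<k+\delta$, then $p_{k',\rho}(0)=\kappa_{k',\rho}>\kappa_{k,\rho}\ge\kappa$ for all $\rho\ge\rho_*-\delta$. So Lemma \ref{sliding} gives $P<p_{k',\rho}(V)$ on $\{V\le1\}$ for these $\rho$.

Letting $k'\to k$ in both cases, we find that (\ref{weak}) holds for all $\rho\ge\rho_*-\delta$. This contradicts the definition of $\rho_*$. Hence $\rho_*=\rho_0$.
\fin

We can now prove the estimates on which the rest of the paper is based. The passage from a gradient bound to (ii) follows \cite{Bo}, and the expansion at the horizon used for (iii) follows \cite{CS}.

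\begin{theorem}\label{estimates}
Let $(M,g,V)$ be an ALAdS static vacuum with $\Sigma\neq\emptyset$, and let $k\in\R$ satisfy $R_\gamma\ge(n-1)(n-2)k$. Then $\kappa^2\ge n(n-2)k$. Put
$$r_+=\frac{\kappa+\sqrt{\kappa^2-n(n-2)k}}{n}.$$
Either $(M,g,V)$ is the Kottler vacuum over $(N,\gamma)$ with parameters $(k,r_+)$, or $\kappa^2>n(n-2)k$ and the following strict inequalities hold:
\begin{itemize}
\item[(i)] $|\nabla V|<p_{k,r_+}(V)$ on $M\setminus\Sigma$;
\item[(ii)] $\sum_j\kappa_j|\Sigma_j|<\kappa\,r_+^{n-1}|N|$;
\item[(iii)] $R_{\Sigma_j}>(n-1)(n-2)k/r_+^2$ at each point of each hottest horizon.
\end{itemize}
For that Kottler vacuum, (i), (ii) and (iii) become equalities.
\end{theorem}

\pf
Let $(k,\rho)$ be admissible, and let $r$ and $p$ stand for $r_{k,\rho}(V)$ and $p_{k,\rho}(V)$. By (\ref{vacuum}) and (\ref{first}),
$$\operatorname{div}\Big(\frac{\nabla V}{r^{n-1}p}\Big)=\frac{nV}{r^{n-1}p}\Big(1-\frac{P^2}{p^2}\Big).$$
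Integrate this over $\{V\le b\}$ and let $b\to\infty$. By Lemma \ref{ends} the flux through $\{V=b\}$ tends to $|N|$. Hence, if $P<p_{k,\rho}(V)$ on $M\setminus\Sigma$, then
\begin{equation}\label{area}
\sum_j\kappa_j|\Sigma_j|<\kappa_{k,\rho}\,\rho^{n-1}|N|=\tfrac12\big(n\rho^n+(n-2)k\rho^{n-2}\big)|N| .
\end{equation}

Suppose first that $\kappa^2\le n(n-2)k$. Then $k>0$ and
$$\kappa_{k,\rho}\ge\sqrt{n(n-2)k}\ge\kappa\qquad\text{for all }\rho>0,$$
so Proposition \ref{gradient} applies with every $\rho_0>0$. As $n\ge3$, the right side of (\ref{area}) tends to $0$ with $\rho$, while the left side is a positive constant. So the second alternative of the proposition fails for small $\rho_0$, and $(M,g,V)$ is a Kottler vacuum with parameters $(k,\rho)$ for some $\rho>0$. Then $\kappa=\kappa_{k,\rho}$, which forces $\kappa^2=n(n-2)k$ and $\rho=\kappa/n=r_+$. This proves the theorem in this case.

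Suppose now that $\kappa^2>n(n-2)k$. The number $r_+$ is the larger root of $n\rho^2-2\kappa\rho+(n-2)k$. Thus $\kappa_{k,r_+}=\kappa$, and $\kappa_{k,\rho}>\kappa$ for $\rho>r_+$. We apply Proposition \ref{gradient} with $\rho_0=r_+$. In its first alternative we must have $\rho=r_+$. In the second we obtain (i), and (ii) follows from (\ref{area}).

It remains to prove (iii) in the second alternative. Take $\delta$ as in $(*)$, with $\rho_*=r_+$. Choose $k'\in(k,k+\delta)$ so close to $k$ that $\kappa^2>n(n-2)k'$ and
$$\rho':=\frac{\kappa+\sqrt{\kappa^2-n(n-2)k'}}{n}>r_+-\delta .$$
Then $\rho'<r_+$, $\kappa_{k',\rho'}=\kappa$, and $\kappa_{k',\rho}>\kappa$ for $\rho>\rho'$. By Lemma \ref{sliding}, $P<p_{k',\rho}(V)$ on $\{V\le1\}$ for all $\rho>\rho'$. Hence $P\le p_{k',\rho'}(V)$ on this set. On a hottest horizon the constant terms in (\ref{horizon}) and (\ref{zero}) agree, and comparing the next terms gives
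$$\frac{R_{\Sigma_j}}{n-1}\ge\frac{(n-2)k'}{\rho'^2}=\frac{2\kappa}{\rho'}-n>\frac{2\kappa}{r_+}-n=\frac{(n-2)k}{r_+^2}.$$
This is (iii). The last assertion is immediate from the definition of the Kottler vacua.
\fin

\section{Null infinities with Killing spinors or positive scalar curvature}

The case $k=1$ of Theorem \ref{estimates} contains the sharp lower bound for the temperature.

\begin{theorem}\label{threshold}
Let $(M,g,V)$ be an $(n+1)$-dimensional ALAdS static vacuum, $n\ge3$, with at least one horizon and with $R_\gamma\ge(n-1)(n-2)$. Then
$$\max_j\kappa_j\ge\sqrt{n(n-2)} .$$
Equality holds if and only if $\Ric_\gamma=(n-2)\gamma$ and $(M,g,V)$ is the critical Kottler vacuum over $(N,\gamma)$. \hfill q.e.d.
\end{theorem}

Suppose now that $M$ is spin, and give $N$ the induced spin structure. A spinor field $\varphi$ on $(N,\gamma)$ satisfying $\nabla_Y\varphi=\mu\,Y\cdot\varphi$ for a constant $\mu$ is a \emph{Killing spinor} if $\mu\neq0$, and is \emph{parallel} if $\mu=0$. If the closed connected manifold $N$ carries a non-trivial one, then $\mu$ is real and $\Ric_\gamma=(n-2)k\gamma$ with $k=4\mu^2$ (see \cite{BFGK}).

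\begin{theorem}\label{spin}
Let $(M,g,V)$ be an $(n+1)$-dimensional smoothly ALAdS spin static vacuum, $n\ge3$, possibly with horizons. Suppose that $(N,\gamma)$ is connected and carries a non-trivial Killing or parallel spinor, and write $R_\gamma=(n-1)(n-2)k$.
\begin{itemize}
\item[(a)] If $\kappa_j^2<n(n-2)k$ for every horizon, then there are no horizons and $(M,g,V)$ is the AdS spacetime.
\item[(b)] If $\kappa_j^2\le n(n-2)k$ for every horizon, then $(M,g,V)$ is the AdS spacetime or the critical Kottler vacuum over $(N,\gamma)$.
\end{itemize}
In neither statement can $n(n-2)k$ be replaced by a larger number.
\end{theorem}

\pf
If $\Sigma\ne\emptyset$, Theorem \ref{estimates} excludes the hypothesis of (a), and shows under the hypothesis of (b) that the vacuum is the critical Kottler one. If $\Sigma=\emptyset$, we apply the theorem of Hijazi and Montiel quoted in the Introduction.

As for optimality, the Kottler vacua over $(N,\gamma)$ are spin and induce the given spin structure on $N$. Their surface gravities take every value greater than $\sqrt{n(n-2)k}$, and also this value itself when $k>0$.
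\fin

For the round sphere the spin assumption is not needed. We use the following result of Chang, Yang and Zhang \cite[Theorem 2]{CYZ}, in which $\Sp^1(\lambda)$ is the circle of length $2\pi\lambda$: for $n\ge3$ there is $\lambda_0(n)$ such that, if $\lambda\ge\lambda_0(n)$, every Poincar\'e--Einstein manifold with conformal infinity $\Sp^1(\lambda)\times\Sp^{n-1}$ is the hyperbolic manifold $\Sp^1\times B^n$.

\begin{corollary}\label{sphere}
Let $(M,g,V)$ be a smoothly ALAdS static vacuum, not necessarily spin, such that $(N,\gamma)$ is the unit round sphere. If no horizon has surface gravity greater than $\sqrt{n(n-2)}$, then $(M,g,V)$ is the AdS spacetime or the critical Schwarzschild--AdS black hole.
\end{corollary}

\pf
If $\Sigma\neq\emptyset$, apply Theorem \ref{threshold}. If $\Sigma=\emptyset$, then for every $\lambda$ the metric $V^2d\theta^2+g$ on $\Sp^1(\lambda)\times M$ is Poincar\'e--Einstein with conformal infinity $\Sp^1(\lambda)\times\Sp^{n-1}$. Taking $\lambda$ large, we see that it has constant curvature $-1$. So does the totally geodesic slice $(M,g)$, and (\ref{vacuum}) becomes $\nabla^2V=Vg$. Since $V$ has a critical point, namely its minimum, $(M,g,V)$ is the AdS triple by \cite[Theorem C]{K}.
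\fin

If all the horizons have surface gravity $1/\lambda$, the metric $V^2d\theta^2+g$ on $\Sp^1(\lambda)\times(M\setminus\Sigma)$ closes up smoothly along $\Sigma$ (see \cite{HP,HW}). For a smoothly ALAdS vacuum we call the resulting Poincar\'e--Einstein manifold a \emph{static filling} of $\Sp^1(\lambda)\times N$. Corollary \ref{sphere} and Theorem \ref{estimates} give the following.

\begin{corollary}\label{fillings}
Let $n\ge3$ and $\lambda_c=1/\sqrt{n(n-2)}$. If $\lambda>\lambda_c$, the hyperbolic manifold $\Sp^1\times B^n$ is the only static filling of $\Sp^1(\lambda)\times\Sp^{n-1}$. If $\lambda=\lambda_c$, there is exactly one more, the critical Schwarzschild--AdS metric. If $\lambda<\lambda_c$, the large Schwarzschild--AdS metric is the unique static filling with the largest total horizon volume.
\end{corollary}

\begin{remark}{\rm
For $n=3$ and $k=1$, item (iii) of Theorem \ref{estimates} shows that a hottest horizon has positive curvature. Under the hypotheses of \cite{HW} it is therefore the unique spherical horizon. So, for conformally compact vacua, we recover the bound on the surface gravity, its equality case and the upper area bound of that paper. We do not recover its lower area bound.
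}\end{remark}

\section{Null infinities with parallel spinors or non-positive scalar curvature}

When $k\le0$, items (ii) and (iii) of Theorem \ref{estimates} combine into a topological restriction. For a closed connected Riemannian manifold $(S,h)$ of dimension $d\ge3$, let
$$Y(h)=\inf_{u\ne0}\frac{\int_S\big(\frac{4(d-1)}{d-2}|\nabla u|^2+R_hu^2\big)}{\big(\int_S|u|^{2d/(d-2)}\big)^{(d-2)/d}}$$
be the Yamabe constant. For $d=2$ put $Y(h)=\int_SR_h=4\pi\chi(S)$. The \emph{Yamabe invariant} of $S$ is $\sigma(S)=\sup_hY(h)$. It is positive if and only if $S$ admits a metric of positive scalar curvature. By the H\"older inequality (trivially, if $d=2$),
\begin{equation}\label{yamabe}
\sigma(S)\ge Y(h)\ge\min\{0,\min R_h\}\,|S|_h^{2/d}.
\end{equation}

\begin{theorem}\label{nonpositive}
Let $(M,g,V)$ be an $(n+1)$-dimensional ALAdS static vacuum, $n\ge3$, with $R_\gamma\ge(n-1)(n-2)k$ for some $k\le0$. Suppose that some hottest horizon $\Sigma_j$ satisfies
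$$\sigma(\Sigma_j)\le(n-1)(n-2)\,k\,|N|^{2/(n-1)} .$$
Then $\Ric_\gamma=(n-2)k\gamma$ and $(M,g,V)$ is a Kottler vacuum over $(N,\gamma)$. In particular, $\Sigma_j$ is the only horizon.
\end{theorem}

\pf
Suppose not. Then (ii) and (iii) of Theorem \ref{estimates} hold. If $k=0$, item (iii) says that $\Sigma_j$ has positive scalar curvature, so $\sigma(\Sigma_j)>0$, contrary to the hypothesis. If $k<0$, item (ii) gives $|\Sigma_j|<r_+^{n-1}|N|$. Together with (iii) and (\ref{yamabe}), this yields
$$\sigma(\Sigma_j)>\frac{(n-1)(n-2)k}{r_+^2}\,|\Sigma_j|^{2/(n-1)}>(n-1)(n-2)\,k\,|N|^{2/(n-1)},$$
again a contradiction.
\fin

We first take $k=0$. This covers every null infinity with a parallel spinor, and so complements Theorem \ref{spin}. Recall that the $\alpha$-invariant of a closed spin manifold is an additive spin bordism invariant which vanishes in the presence of positive scalar curvature \cite{Hit}. It is non-zero, for example, for K3 surfaces, for $\mathrm{Spin}(7)$-manifolds, and for the $2$-torus with the spin structure which carries parallel spinors.

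\begin{corollary}\label{parallel}
Let $(M,g,V)$ be an ALAdS static vacuum with $R_\gamma\ge0$. Then $\gamma$ is Ricci-flat and $(M,g,V)$ is a Kottler vacuum in each of the following cases:
\begin{itemize}
\item[(a)] some hottest horizon admits no metric of positive scalar curvature;
\item[(b)] $M$ is spin, $\alpha(N)\ne0$, and all horizons have the same surface gravity.
\end{itemize}
\end{corollary}

\pf
Case (a) is Theorem \ref{nonpositive} with $k=0$. In case (b), $\overline M$ is a spin bordism between $N$ and $\Sigma$. So $\Sigma$ has a component with non-zero $\alpha$-invariant. This component is a hottest horizon, and (a) applies.
\fin

In low dimensions the hypothesis of Theorem \ref{nonpositive} is also purely topological when $k<0$.

\begin{corollary}\label{genus}
Let $(M,g,V)$ be an ALAdS static vacuum with $N$ connected, and let $\Sigma_j$ be a hottest horizon. Whatever the value of $\kappa$, the vacuum is a Kottler vacuum over $(N,\gamma)$ in each of the following cases:
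\begin{itemize}
\item[(a)] $n=3$, $\gamma$ has constant non-positive curvature, and $\chi(\Sigma_j)\le\chi(N)$;
\item[(b)] $\Sigma_j$ is diffeomorphic to $N$, and $(N,\gamma)$ is a flat manifold of any dimension, a hyperbolic $3$-manifold, or a K\"ahler--Einstein complex surface of negative scalar curvature.
\end{itemize}
\end{corollary}

\pf
Write $R_\gamma=(n-1)(n-2)k$. In all these cases
$$\sigma(N)=R_\gamma\,|N|^{2/(n-1)} .$$
For surfaces this is the Gauss--Bonnet theorem. For flat manifolds it follows from \cite{GL}. For hyperbolic $3$-manifolds it is a consequence of Perelman's work (see \cite{AIL} and \cite[\S93]{KL}), and for K\"ahler--Einstein surfaces it is due to LeBrun \cite{Le}. Since $\sigma(\Sigma_j)\le\sigma(N)$ by hypothesis, Theorem \ref{nonpositive} applies.
\fin

\section{The role of the hypotheses}

We end with two examples which show the limits of these results, and with the case that remains open.\medskip

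\noindent\textbf{Example 1.} In Theorem \ref{spin} the spin assumption is used only when there is no horizon, and in that case it cannot be dropped. For an integer $q\ge3$, let $a^2=q^2/4-1$ and $U(r)=1-a^4/r^4$. The Eguchi--Hanson soliton of Clarkson and Mann \cite{CM} is given by $V=\sqrt{1+r^2}$ and
$$g=\frac{dr^2}{(1+r^2)U}+\frac{r^2U}{4}(d\psi+\cos\vartheta\,d\phi)^2+\frac{r^2}{4}(d\vartheta^2+\sin^2\vartheta\,d\phi^2),$$
where $r\ge a$ and $\psi$ has period $4\pi/q$. It is a smooth static vacuum without horizons, on a plane bundle of Euler number $\pm q$ over $\Sp^2$. Its infinity is the round lens space $\Sp^3/\mathbb Z_q$. For odd $q$, the unique spin structure of this lens space carries Killing spinors, but $M$ is not spin.\medskip

\noindent\textbf{Example 2.} Above the critical temperature, the small and the large Kottler vacua over $(N,\gamma)$ have the same surface gravity, so these data no longer determine the solution. Moreover, Delay \cite{De} has constructed Poincar\'e--Einstein metrics which bifurcate from Kottler black holes and keep the same conformal infinity. In his examples $N$ is the product of a B\"ohm metric on $\Sp^3\times\Sp^2$ with a round $\Sp^2$. So one should not expect an analogue of Corollary \ref{genus} for arbitrary Einstein infinities with $k>0$.\medskip

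When $(N,\gamma)$ is the round sphere and $\kappa>\sqrt{n(n-2)}$, we do not know whether every static black hole is one of the two Schwarzschild--AdS solutions. The argument of Theorem \ref{nonpositive} does not decide this. For $k>0$ it would need a lower bound for the volume of the horizon, whereas Theorem \ref{estimates} gives an upper bound. What Theorem \ref{estimates} does show is that any other solution must have strictly smaller horizon volume $\sum_j(\kappa_j/\kappa)|\Sigma_j|$ than the large black hole of the same temperature, and hottest horizons of everywhere strictly larger scalar curvature.

\begin{thebibliography}{BFGK}

\bibitem[AIL]{AIL} K. Akutagawa, M. Ishida, C. LeBrun, \emph{Perelman's invariant, Ricci flow, and the Yamabe invariants of smooth manifolds}, Arch. Math. \textbf{88} (2007), 71--76.

\bibitem[BFGK]{BFGK} H. Baum, T. Friedrich, R. Grunewald, I. Kath, \emph{Twistors and Killing Spinors on Riemannian Manifolds}, Teubner, 1991.

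\bibitem[BS]{BS} R. Beig, W. Simon, \emph{On the uniqueness of static perfect-fluid solutions in general relativity}, Comm. Math. Phys. \textbf{144} (1992), 373--390.

\bibitem[Bo]{Bo} S. Borghini, \emph{Static black hole uniqueness for nonpositive masses}, arXiv:2008.09578.

\bibitem[BM]{BM} S. Borghini, L. Mazzieri, \emph{On the mass of static metrics with positive cosmological constant: II}, Comm. Math. Phys. \textbf{377} (2020), 2079--2158.

\bibitem[BGH]{BGH} W. Boucher, G. W. Gibbons, G. T. Horowitz, \emph{Uniqueness theorem for anti-de Sitter spacetime}, Phys. Rev. D \textbf{30} (1984), 2447--2451.

\bibitem[CYZ]{CYZ} S.-Y. A. Chang, P. Yang, R. Zhang, \emph{On the Poincar\'e--Einstein manifolds with cylindrical conformal infinity}, arXiv:2509.20325.

\bibitem[CH]{CH} P. T. Chru\'sciel, M. Herzlich, \emph{The mass of asymptotically hyperbolic Riemannian manifolds}, Pacific J. Math. \textbf{212} (2003), 231--264.

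\bibitem[CS]{CS} P. T. Chru\'sciel, W. Simon, \emph{Towards the classification of static vacuum spacetimes with negative cosmological constant}, J. Math. Phys. \textbf{42} (2001), 1779--1817.

\bibitem[CM]{CM} R. Clarkson, R. B. Mann, \emph{Soliton solutions to the Einstein equations in five dimensions}, Phys. Rev. Lett. \textbf{96} (2006), 051104.

\bibitem[De]{De} E. Delay, \emph{Symmetry breaking Poincar\'e--Einstein metrics and non-extendable boundary Killing fields}, arXiv:2611.30754.

\bibitem[GT]{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem[GL]{GL} M. Gromov, H. B. Lawson, \emph{Spin and scalar curvature in the presence of a fundamental group. I}, Ann. of Math. \textbf{111} (1980), 209--230.

\bibitem[HW]{HW} B. Harvie, Y.-K. Wang, \emph{On the geometry and uniqueness of asymptotically locally hyperbolic static vacuum black holes}, arXiv:2509.18026.

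\bibitem[HP]{HP} S. W. Hawking, D. N. Page, \emph{Thermodynamics of black holes in anti-de Sitter space}, Comm. Math. Phys. \textbf{87} (1983), 577--588.

\bibitem[HiW]{HiW} A. Hickling, T. Wiseman, \emph{AdS/CFT and the geometry of an energy gap}, arXiv:1507.00015.

\bibitem[HM]{HM} O. Hijazi, S. Montiel, \emph{Uniqueness of the AdS spacetime among static vacua with prescribed null infinity}, Adv. Theor. Math. Phys. \textbf{18} (2014); arXiv:1211.5651.

\bibitem[Hit]{Hit} N. Hitchin, \emph{Harmonic spinors}, Adv. Math. \textbf{14} (1974), 1--55.

\bibitem[K]{K} M. Kanai, \emph{On a differential equation characterizing a Riemannian structure of a manifold}, Tokyo J. Math. \textbf{6} (1983), 143--151.

\bibitem[KL]{KL} B. Kleiner, J. Lott, \emph{Notes on Perelman's papers}, Geom. Topol. \textbf{12} (2008), 2587--2855.

\bibitem[Le]{Le} C. LeBrun, \emph{Four-manifolds without Einstein metrics}, Math. Res. Lett. \textbf{3} (1996), 133--147.

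\bibitem[LN]{LN} D. A. Lee, A. Neves, \emph{The Penrose inequality for asymptotically locally hyperbolic spaces with nonpositive mass}, Comm. Math. Phys. \textbf{339} (2015), 327--352.

\bibitem[Q]{Q} J. Qing, \emph{On the uniqueness of the AdS space-time in higher dimensions}, Ann. Henri Poincar\'e \textbf{5} (2004), 245--260.

\bibitem[Wa]{Wa} X. Wang, \emph{On the uniqueness of the AdS spacetime}, Acta Math. Sin. (Engl. Ser.) \textbf{21} (2005), 917--922.

\end{thebibliography}

\end{document}
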